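\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\LM}{\overline{LM}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Graded Ehrhart theory is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
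\maketitle

\begin{abstract}
We prove that no algorithm decides whether the $q$-Ehrhart series of a lattice polytope is rational, or whether two lattice polytopes have the same $q$-Ehrhart series. This holds in a fixed dimension, and even with a fixed set of facet directions. In particular, the polytopes satisfying the rationality conjecture of Reiner and Rhoades cannot be listed by any algorithm. Through Cavey's toric description of the harmonic algebra, we deduce that Zariski's Riemann--Roch problem is undecidable on a single smooth projective variety. One may take a toric variety blown up at one point, or the moduli space $\Mbar_{0,\ell}$ for any large $\ell$.
\end{abstract}

\section{Introduction}

For a lattice polytope $P\subseteq\R^n$, the \textit{Ehrhart series} $E_P(t)=\sum_{m\geq0}|mP\cap\Z^n|\,t^m$ is a rational function determined by its first $n+1$ coefficients. Reiner and Rhoades \cite{RR24} refined it to the \textit{$q$-Ehrhart series}
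\[ E_P(t,q)=\sum_{m\geq0} i_P(m;q)\,t^m. \]
The coefficient of $q^d$ in $i_P(m;q)$ is the dimension of the space of functions on $mP\cap\Z^n$ given by polynomials of degree at most $d$, modulo those given by polynomials of smaller degree. They showed that $E_P(t,q)$ is the Hilbert series of a bigraded ring, the \textit{harmonic algebra} $\cH_P$. The first part of their main conjecture reads as follows.

\begin{conjecture}[{\cite[Conjecture 1.1]{RR24}}]\label{conj}
For every lattice polytope $P$, the series $E_P(t,q)$ is a polynomial in $\Z[t,q]$ divided by a product of factors $1-t^bq^c$.
\end{conjecture}

This is known for antiblocking and order polytopes \cite{RR24}, unimodular zonotopes \cite{CP26}, hyperplane slices of cubes \cite{LM26}, and type $A$ alcoved polytopes \cite{KMT26}. It holds whenever $\cH_P$ is finitely generated, and Miyashita \cite{Mi26} proved the accompanying reciprocity law when $\cH_P$ is also Cohen--Macaulay. Cavey \cite{C26}, using work of Gonz\'alez and Karu \cite{GK16}, showed that $\cH_P$ need not be finitely generated, and left the question of rationality open.

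In view of these results, one would like to know exactly which polytopes satisfy Conjecture \ref{conj}, and how to compute $E_P(t,q)$ for the others. Our main theorem says that neither question has an algorithmic answer.

\begin{theorem}\label{thm:main}
There is an integer $n$ such that both of the following problems are undecidable for lattice polytopes in $\R^n$.
\begin{enumerate}
\item Given $P$, is $E_P(t,q)$ a rational function?
\item Given $P$ and $Q$, is $E_P(t,q)=E_Q(t,q)$?
\end{enumerate}
Moreover, there are two lattice polytopes $P,P'\subseteq\R^n$ such that the set of $a\in\N$ for which $E_{P+aP'}(t,q)$ is rational is not computably enumerable.
\end{theorem}

Each polynomial $i_P(m;q)$ can be found by linear algebra. Part (2) therefore implies that no computable function of $P$ and $Q$ bounds the first dilation at which their series differ. We deduce Theorem \ref{thm:main} from the following more precise statement, proved in Section \ref{sec:construction}. Call a power series in $t$ over a field $\mathbb K$ \textit{D-finite} if it satisfies a nonzero linear differential equation with coefficients in $\mathbb K[t]$. Rational and algebraic series are D-finite.

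\begin{theorem}\label{thm:encoding}
Let $\cA\subseteq\N$ be computably enumerable. There are an integer $n$ and two families of lattice polytopes $P_a,Q_a\subseteq\R^n$, $a\in\N$, each of the form $\{z\mid Az\leq b+ab'\}$ with fixed integer data $A,b,b'$, such that:
\begin{enumerate}
\item $P_a$ and $Q_a$ have the same Ehrhart series, and $E_{Q_a}(t,q)$ has the form predicted by Conjecture \ref{conj};
\item if $a\notin\cA$, then $E_{P_a}(t,q)=E_{Q_a}(t,q)$;
\item if $a\in\cA$, then $E_{P_a}(t,q)$ is not D-finite over $\C(q)$.
\end{enumerate}
\end{theorem}

For instance, there is a lattice polytope that satisfies Conjecture \ref{conj} if and only if ZFC is consistent. The proof of Theorem \ref{thm:encoding} is a reduction from Hilbert's tenth problem, and the next example shows how multiplication enters.

\begin{example}\label{ex:cube}
For integers $a,b,c$, let $Z\subseteq\Z^5$ consist of the eight points
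\[ (\sigma_0,\ \sigma_1,\ \sigma_2,\ \sigma_0\sigma_1+a\sigma_0\sigma_2,\ b\sigma_0\sigma_1+c\sigma_0\sigma_2),\qquad \sigma_0,\sigma_1,\sigma_2\in\{\pm1\}. \]
Every function on $Z$ is given by a quadratic polynomial. The affine-linear functions span a space of dimension $4+\rank\left(\begin{smallmatrix}1&a\\ b&c\end{smallmatrix}\right)$. So the $q$-analogue of $|Z|$ is $1+4q+3q^2$ when $c=ab$, and $1+5q+2q^2$ otherwise.
\end{example}

The difficulty is that a polytope contains far more than a few chosen points, and all of its dilates must be controlled. We build polytopes whose lattice points split into \textit{shells}, each a twisted cube as in Example \ref{ex:cube} thickened by a simplex. We show that the shells contribute to $i_P(m;q)$ independently. The twisting matrix varies from shell to shell, and it drops rank only at solutions of a given Diophantine system.

The idea of recording Diophantine solutions as deviations from a rational Hilbert series is due to Anick \cite{A85}, who used it for finitely presented noncommutative algebras. Our separation of the shells is a form of Newton interpolation, related to the column-by-column argument for triangles in \cite{GK16}.

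We now turn to geometry. Cavey \cite{C26} expressed $i_P(m;q)$ through linear systems on $\Bl_eX_P$, the toric variety of $P$ blown up at the identity of its torus. This links our results to Zariski's \textit{Riemann--Roch problem} \cite{Z62}, which asks for the function $m\mapsto h^0(Y,mL)$ attached to a divisor $L$ on a projective variety $Y$. For effective divisors on complex surfaces, Cutkosky and Srinivas \cite{CS93} proved that this function is eventually a polynomial plus a periodic function, so its generating series is rational. In higher dimensions its leading coefficient can be irrational \cite{CS93} or transcendental \cite{KLM13}. In Section \ref{sec:toric} we show that one cannot tell when the behavior seen on surfaces occurs.

\begin{theorem}\label{thm:RR}
There is a smooth projective toric variety $X$ such that both of the following problems are undecidable on $Y=\Bl_eX$.
\begin{enumerate}
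\item Given $L\in\Pic(Y)$, is $\sum_{m\geq0}h^0(Y,mL)\,t^m$ a rational function?
\item Given $L,L'\in\Pic(Y)$, is $h^0(Y,mL)=h^0(Y,mL')$ for all $m\geq0$?
\end{enumerate}
The same is true for the moduli space $Y=\Mbar_{0,\ell}$ of stable $\ell$-pointed rational curves, for every sufficiently large $\ell$.
\end{theorem}

Here $Y$ is fixed, and the input consists only of vectors in the lattice $\Pic(Y)$. It was previously known that for large $\ell$ the space $\Mbar_{0,\ell}$ is not a Mori dream space \cite{CT15} and has a non-polyhedral effective cone \cite{CLTU23}.

Two questions remain. The dimension in Theorem \ref{thm:main} is large, and we do not know whether the same problems are decidable for polygons. We also do not settle whether finite generation of $\cH_P$ is decidable. Unlike rationality, finite generation can always be confirmed when it holds: compute the Hilbert series of the subalgebra generated in dilation degrees at most $j$, for $j=1,2,\dots$, until it equals $E_P(t)$. By Theorem \ref{thm:main}, no condition that can be confirmed in this sense is equivalent to the rationality of $E_P(t,q)$.

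\section{Background}\label{sec:background}

We work over $\C$, write $\N=\{0,1,2,\dots\}$, and put $|\gamma|=\sum_j\gamma_j$ for $\gamma\in\N^N$.

\begin{definition}
For a finite set $Z\subseteq\C^n$, let $\HF_Z(d)$ be the dimension of the space of functions on $Z$ that are restrictions of polynomials of degree at most $d$, with $\HF_Z(d)=0$ for $d<0$. Put
\[ \Hilb_Z(q)=(1-q)\sum_{d\geq0}\HF_Z(d)\,q^d,\qquad i_P(m;q)=\Hilb_{mP\cap\Z^n}(q). \]
\end{definition}

The polynomial $\Hilb_Z(q)$ is the Hilbert series of the ring $\C[x_1,\dots,x_n]/\operatorname{gr}I(Z)$ used in \cite{RR24}. It is unchanged when an injective affine map is applied to $Z$.

There is a dual description. Let $U_Z$ be the span of the power series $\exp(z\cdot X)$ for $z\in Z$, and let $F_d(Z)\subseteq U_Z$ be the subspace of series of order at least $d$. The series $\sum_z c_z\exp(z\cdot X)$ lies in $F_d(Z)$ exactly when $\sum_zc_zf(z)=0$ for all polynomials $f$ of degree less than $d$. Hence
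\begin{equation}\label{eq:dual}
\dim F_d(Z)=|Z|-\HF_Z(d-1).
\end{equation}
Let $(V_Z)_d$ be the space of degree $d$ parts of elements of $F_d(Z)$. Then $V_Z=\bigoplus_d(V_Z)_d$ has dimension $|Z|$ and Hilbert series $\Hilb_Z(q)$. It is the \textit{harmonic space} of $Z$ \cite[Section 4]{RR24}. If $Z\subseteq\Z^n$, the substitution $x_i=\exp(X_i)$ identifies $F_d(Z)$ with the Laurent polynomials supported on $Z$ that vanish to order at least $d$ at $e=(1,\dots,1)$. This is the filtration of \cite[Theorem 1.2]{C26}.

Lowest degree parts multiply, so a dimension count gives $V_{Z\times Z'}=V_Z\otimes V_{Z'}$. For $h\in\Z$ let
\[ \Delta_h=\{v\in\N^N \mid |v|\leq h\}, \]
which is empty for $h<0$. The products $\prod_j(\exp(Y_j)-1)^{\gamma_j}$ with $|\gamma|\leq h$ show that $V_{\Delta_h}$ is the space of all polynomials of degree at most $h$ in $Y_1,\dots,Y_N$. Consequently, on any translate of $\Delta_h$, every function is given by a unique polynomial of degree at most $h$.

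We use two results from logic. The first is the Davis--Putnam--Robinson--Matiyasevich theorem. The degree is reduced to two by introducing a new unknown for each monomial.

\begin{theorem}[see \cite{M93}]\label{thm:DPRM}
If $\cA\subseteq\N$ is computably enumerable, there is a finite system of integer polynomial equations of degree at most two such that $\cA$ is the set of first coordinates of its solutions in nonnegative integers.
\end{theorem}

A subset of $\N^j$ is a \textit{Presburger set} if it is first-order definable from addition and order. In particular, its definition may use integer linear forms, absolute values, minima, and rounded division by a constant.

\begin{theorem}[\cite{GS66,I69}]\label{thm:presburger}
Every Presburger subset of $\N^j$ is a finite disjoint union of sets $v_0+\N v_1+\cdots+\N v_l$, where $v_0,\dots,v_l\in\N^j$ and $v_1,\dots,v_l$ are linearly independent.
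\end{theorem}

Finally, we record a standard obstruction to D-finiteness.

\begin{lemma}\label{lem:gaps}
Let $\mathbb K$ be a field of characteristic zero and $J=\sum J_mt^m\in\mathbb K[[t]]$. Suppose that $\{m\mid J_m\neq0\}$ is infinite and that the gaps between its consecutive elements tend to infinity. Then $R+J$ is not D-finite for any rational series $R\in\mathbb K[[t]]$.
\end{lemma}

\begin{proof}
Otherwise $J$ is D-finite. It then satisfies a recurrence $p_0(m)J_m+\cdots+p_l(m)J_{m-l}=0$ for large $m$, with polynomials $p_i$ and $p_0\neq0$ \cite[Section 6.4]{S99}. For large $m$ with $J_m\neq0$, the first term is the only nonzero one, which is impossible.
\end{proof}

\section{Graded point counts via shells}\label{sec:shells}

Fix $k\geq1$ and $N>k$. We write points of $\Z^{k+1}\times\Z^N$ as $(x,u)$ with $x=(x_0,\dots,x_k)$. For $Z\subseteq\Z^{k+1}\times\Z^N$ and $r\in\N^{k+1}$, the \textit{shell} $Z_r$ is the part of $Z$ lying over the cube
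\[ C_r=\{x\mid |x_i|=r_i\text{ for all }i\}. \]
Put $\nu(r)=\sum_i\max(2r_i-1,0)$. The first result says that the shells do not interact if their fibers shrink quickly.

\begin{proposition}\label{prop:shells}
Let $h\colon\N^{k+1}\to\Z$ be a function that drops by at least $k+2$ whenever one coordinate of $r$ increases by one. Suppose that for every $r$, the fiber of $Z$ over each point of $C_r$ is a translate of $\Delta_{h(r)}$. Then
\[ \HF_Z(d)=\sum_r\HF_{Z_r}(d-\nu(r)),\qquad\text{and hence}\qquad \Hilb_Z(q)=\sum_rq^{\nu(r)}\Hilb_{Z_r}(q). \]
\end{proposition}

\begin{proof}
Only finitely many shells are nonempty. Let
\[ \pi_r(x)=\prod_{i=0}^k\ \prod_{j\in\Z,\ |j|<r_i}(x_i-j), \]
a polynomial of degree $\nu(r)$. Let $M_r$ be the space of polynomials in $(x,u)$ that have degree at most one in each $x_i$ with $r_i>0$, and do not involve the other $x_i$.

Fix $d$, and let $S_r$ consist of the products $\pi_rg$ with $g\in M_r$ and $\deg g\leq d-\nu(r)$. The polynomials of degree at most $d$ form the direct sum $\bigoplus_rS_r$. Indeed, in one variable the polynomials $\pi_0,\pi_1,x\pi_1,\pi_2,x\pi_2,\dots$ are monic of degrees $0,1,2,3,4,\dots$, and we multiply these bases together with the monomials in $u$.

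The polynomial $\pi_r$ vanishes on $Z_{r'}$ unless $r'\geq r$ coordinatewise, and it has no zero on $Z_r$. So the restriction map
\[ \phi\colon\bigoplus_rS_r\longrightarrow\bigoplus_r\C^{Z_r} \]
is block triangular. On $Z_r$, any polynomial agrees with an element of $M_r$ of no larger degree. The diagonal block $\phi_r\colon S_r\to\C^{Z_r}$ therefore has rank $\HF_{Z_r}(d-\nu(r))$.

We claim that if $\phi_r$ is not injective, then $\phi_{r'}$ is surjective for every $r'>r$. Let $\pi_rg$ be a nonzero element of $\ker\phi_r$. Since $g\in M_r$, there is some $x\in C_r$ for which $g(x,\cdot)$ is a nonzero polynomial. It vanishes on a translate of $\Delta_{h(r)}$, so its degree exceeds $h(r)$. Thus $d\geq\nu(r)+h(r)+1$. For $r'>r$, put $j=|r'|-|r|\geq1$. Then $\nu(r')\leq\nu(r)+2j$ and $h(r)\geq h(r')+(k+2)j$, so
\[ d-\nu(r')\geq h(r')+kj+1\geq h(r')+k+1. \]
Every function on $Z_{r'}$ is given by a polynomial of degree at most $h(r')+k+1$: multiply the indicator functions of the points of $C_{r'}$, which have degree at most $k+1$, by interpolating polynomials on the fibers. This proves the claim.

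Order the indices $r$ by increasing $|r|$, breaking ties arbitrarily. The first nonzero component of an element of $\ker\phi$ lies in some $\ker\phi_r$. Conversely, by the claim, any nonzero element of $\ker\phi_r$ can be corrected by elements of $S_{r'}$, taken for $r'>r$ in order, until it vanishes on all of $Z$. Hence $\dim\ker\phi=\sum_r\dim\ker\phi_r$, and so $\rank\phi=\sum_r\rank\phi_r$.
\end{proof}

To study a single shell, we cut it into two parallel slabs.

\begin{lemma}\label{lem:slabs}
If $Z=(\{0\}\times Z_0)\cup(\{1\}\times Z_1)$ for finite sets $Z_0,Z_1\subseteq\C^n$, then
\[ \HF_Z(d)=\HF_{Z_0}(d-1)+\HF_{Z_1}(d-1)+\dim(V_{Z_0}+V_{Z_1})_d. \]
\end{lemma}

\begin{proof}
Each element of $U_Z$ can be written uniquely as
\[ f_0+\exp(X_0)f_1=(f_0+f_1)+X_0f_1+\tfrac12X_0^2f_1+\cdots \]
with $f_i\in U_{Z_i}$. It has order greater than $d$ exactly when $f_0\in F_d(Z_0)$, $f_1\in F_d(Z_1)$, and the degree $d$ parts of $f_0$ and $f_1$ sum to zero. Count these linear conditions and apply \eqref{eq:dual}.
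\end{proof}

\begin{definition}
For an $N\times k$ matrix $\Lambda$ and $h\in\N$, the \textit{twisted cube} is
\[ T(\Lambda,h)=\{(\sigma_0,\ \sigma,\ \sigma_0\Lambda\sigma+v)\mid\sigma_0\in\{\pm1\},\ \sigma\in\{\pm1\}^k,\ v\in\Delta_h\}. \]
\end{definition}

\begin{proposition}\label{prop:cubes}
Let $h\in\N$.
\begin{enumerate}
\item The function $\HF_{T(\Lambda,h)}$ is the same for all $\Lambda$ of rank $k$. Call it $G_h$.
\item If $\rank\Lambda<k$, then $\HF_{T(\Lambda,h)}(d)\leq G_h(d)$ for all $d$, with strict inequality for $d=h+1$.
\item If $\rank\Lambda=k$, then
\[ \Hilb_{T(\Lambda,h)}(q)=\sum_{\gamma\in\N^N,\ |\gamma|\leq h+k}w\,q^{|\gamma|}, \]
where $w\in\Z[q]$ depends only on the support of $\gamma$ and on $\max(|\gamma|-h,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply the linear automorphism $(\sigma_0,\sigma,u)\mapsto(\sigma_0,\sigma,u+\Lambda\sigma)$. The slab $\sigma_0=-1$ becomes $Z_0=\{\pm1\}^k\times\Delta_h$. The slab $\sigma_0=1$ becomes the image $Z_1$ of $Z_0$ under $(\sigma,v)\mapsto(\sigma,v+2\Lambda\sigma)$.

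The harmonic space $W=V_{Z_0}$ has a basis of monomials $X^IY^\gamma$, where $X^I=\prod_{i\in I}X_i$ for $I\subseteq\{1,\dots,k\}$, and $|\gamma|\leq h$. The space $W_\Lambda=V_{Z_1}$ is the image of $W$ under the substitution
\[ X_i\mapsto X_i+\lambda_i,\qquad\lambda_i=2\sum_j\Lambda_{ji}Y_j. \]
By Lemma \ref{lem:slabs},
\begin{equation}\label{eq:cube}
\HF_{T(\Lambda,h)}(d)=2\HF_{Z_0}(d-1)+\dim(W+W_\Lambda)_d.
\end{equation}

Invertible linear substitutions in $Y$ preserve $W$. If $\Lambda$ has rank $k$, one of them takes $\lambda_i$ to $Y_i$ for all $i$. This proves (1).

The number $\dim(W+W_\Lambda)_d$ is the rank of a matrix whose entries are polynomials in $\Lambda$. It is constant on the dense set of matrices of rank $k$, so it can only be smaller elsewhere. Now take $d=h+1$. The space $W_{h+1}$ is spanned by all monomials $X^IY^\gamma$ of degree $h+1$ with $I\neq\emptyset$. Modulo $W_{h+1}$, the space $(W_\Lambda)_{h+1}$ is spanned by the products $Y^\gamma\prod_{i\in I}\lambda_i$ of degree $h+1$ with $I\neq\emptyset$. Thus $(W+W_\Lambda)_{h+1}/W_{h+1}$ is isomorphic to the degree $h+1$ part of the ideal $(\lambda_1,\dots,\lambda_k)\subseteq\C[Y]$. Its dimension increases strictly with $\rank\Lambda$, which proves (2).

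For (3), take $\lambda_i=Y_i$. Both $W$ and $W_\Lambda$ are then $\N^N$-graded, with $Y_j$ in degree the $j$th unit vector and $X_i$ in the same degree as $Y_i$. Fix a degree $\gamma$, and let $J=\{i\leq k\mid\gamma_i>0\}$ and $\zeta_i=X_i/Y_i$. After division by $Y^\gamma$, the degree $\gamma$ parts of $W$ and $W_\Lambda$ are spanned respectively by
\[ \prod_{i\in I}\zeta_i\qquad\text{and}\qquad\prod_{i\in I}(1+\zeta_i),\qquad\text{for }I\subseteq J\text{ with }|I|\geq|\gamma|-h. \]
So the dimensions of $W_\gamma$ and $(W+W_\Lambda)_\gamma$ depend only on $J$ and $\max(|\gamma|-h,0)$, and they vanish if $|\gamma|>h+k$. By \eqref{eq:cube}, we may take $w=2q\dim W_\gamma+(1-q)\dim(W+W_\Lambda)_\gamma$.
\end{proof}

\section{Diophantine equations via lattice polytopes}\label{sec:construction}

Fix a computably enumerable set $\cA\subseteq\N$. Write the equations of Theorem \ref{thm:DPRM} in unknowns $y_5,\dots,y_k$, with $y_5$ as the first coordinate. Homogenize them to quadratic forms using a new unknown $y_1$, and add the two forms
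\[ y_4^2-2y_2^2-y_1^2,\qquad y_2y_5-y_1y_3. \]
Call the resulting quadratic forms $f_1,\dots,f_s\in\Z[y_1,\dots,y_k]$.

\begin{lemma}\label{lem:equations}
Let $a\in\N$ and let $\alpha$ be a positive integer. The forms $f_1,\dots,f_s$ have a common zero $y\in\N^k$ with
\[ y_1\leq1,\qquad y_2=\alpha,\qquad y_3=a\alpha \]
if and only if $a\in\cA$ and $2\alpha^2+1$ is a square. In that case, if $\alpha$ is large enough in terms of $a$, the zero can be chosen with all $y_i\leq2(\alpha+a\alpha)$.
\end{lemma}

\begin{proof}
The value $y_1=0$ is impossible because $\sqrt2$ is irrational. For $y_1=1$, the two added forms say that $y_4^2=2\alpha^2+1$ and $y_5=a$, and the others are the original equations. For the bound, note that $y_4\leq2\alpha$ and that $y_5,\dots,y_k$ can be chosen independently of $\alpha$.
\end{proof}

For each $l$, choose an integer bilinear form $B_l$ with $B_l(y,y)=f_l(y)$. Let $B(y)$ be the matrix, with $k$ columns, of the following system of linear equations in $c\in\C^k$:
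\[ y_ic_j-y_jc_i=0\quad(i<j),\qquad B_l(y,c)=0\quad(1\leq l\leq s). \]
Its entries are integer linear forms in $y$. For $y\neq0$, the first equations force $c\in\C y$. Hence
\begin{equation}\label{eq:kernel}
\ker B(y)=\begin{cases}\C y&\text{if }f_1(y)=\cdots=f_s(y)=0,\\ 0&\text{otherwise,}\end{cases}\qquad\text{for }y\neq0.
\end{equation}

We now place these matrices on the shells of a polytope. Define functions of $x=(x_0,\dots,x_k)\in\R^{k+1}$ and $(\alpha,\beta)\in\R^2$ by
\begin{gather*}
r_i=|x_i|\quad(0\leq i\leq k),\qquad \rho=\min(r_0,\dots,r_k),\\
y_i=\min(\rho,\ r_i-\rho),\qquad\epsilon_i=\sgn(x_0x_i)\qquad(1\leq i\leq k),\\
\theta=\min(\rho,\ |y_2-\alpha|+|y_3-\beta|).
\end{gather*}
Let $g_1,\dots,g_N$ be the list consisting of the entries of the four vectors
\[ B(y)\epsilon,\qquad-B(y)\epsilon,\qquad\theta\epsilon,\qquad-\theta\epsilon, \]
followed by the two functions
\[ -\tfrac14(1+\epsilon_1)y_1,\qquad-\tfrac14(1-\epsilon_1)y_1. \]
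Define $g'_1,\dots,g'_N$ in the same way, with $\theta$ replaced by $\rho$. Note that $N>k$ and $\sum_jg_j=\sum_jg'_j=-y_1/2$.

The signs $\epsilon_i$ jump only where $\rho=0$, and there $y$ and $\theta$ vanish. So all the $g_j$ and $g'_j$ are continuous. They are also piecewise linear: there is a finite set $\mathcal L$ of nonzero integer linear forms in $(x,\alpha,\beta)$ such that each of them agrees with a rational linear form on every chamber cut out by $\mathcal L$. Enlarge $\mathcal L$ so that it contains $x_0,\dots,x_k$ and is stable under every sign change $x_i\mapsto-x_i$. Put
\[ \psi=C\sum_{\mu\in\mathcal L}|\mu|, \]
where the integer $C\geq2$ is so large that all the functions $\psi+g_j$ and $\psi+g_j'$ are convex. Such a $C$ exists because convexity can be checked across each of the finitely many walls. Across a wall in $\{\mu=0\}$, the linear form representing $g_j$ or $g_j'$ changes by a fixed multiple of $\mu$, while the one representing $\psi$ changes by at least $2C\mu$.

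The function $\psi$ depends on $x$ only through $r$. Moreover, $\psi-C|x_i|$ is convex and even in $x_i$, so $\psi$ grows by at least $C$ when $r_i$ grows by one. By homogeneity, we can fix an integer $K$ such that
\begin{equation}\label{eq:K}
N\psi<K(\alpha+\beta)\qquad\text{whenever }\alpha>0,\ \beta\geq0,\text{ and all }r_i\leq4(\alpha+\beta).
\end{equation}

\begin{definition}
Let $n=k+1+N$. For $\alpha,\beta\geq0$, set
\[ P(\alpha,\beta)=\Big\{(x,u)\in\R^{k+1}\times\R^N\ \Big|\ u_j\geq(\psi+g_j)(x,\alpha,\beta)\text{ for all }j,\quad\sum_ju_j\leq K(\alpha+\beta)\Big\}. \]
Define $Q(\alpha,\beta)$ in the same way, using $g'_j$.
\end{definition}

These sets are bounded, since $\sum_j(\psi+g_j)=N\psi-y_1/2\geq\sum_ir_i$. For $\alpha>0$ they are $n$-dimensional, by \eqref{eq:K}. A convex piecewise linear function is the maximum of its linear pieces. So each of the two families has the form $\{z\mid Az\leq\alpha b_1+\beta b_2\}$ with fixed integer data $A,b_1,b_2$. Let $D$ be a positive integer divisible by all nonzero $n\times n$ minors of the two matrices $A$. By Cramer's rule,
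\[ P_a=P(D,aD)\qquad\text{and}\qquad Q_a=Q(D,aD) \]
are lattice polytopes for all $a\in\N$. Their $m$th dilates are obtained by taking $\alpha=Dm$ and $\beta=aDm$.

\begin{lemma}\label{lem:points}
Let $\alpha,\beta\in\N$, and let $Z$ and $Z'$ be the sets of lattice points of $P(\alpha,\beta)$ and $Q(\alpha,\beta)$. Both satisfy the hypotheses of Proposition \ref{prop:shells}, with the same function
\[ h(r)=K(\alpha+\beta)-N\psi+\lfloor y_1/2\rfloor. \]
Suppose that $h(r)\geq0$. Up to affine isomorphism, the shells are as follows.
\begin{enumerate}
\item If $\rho=0$, both $Z_r$ and $Z'_r$ are $\{\pm1\}^j\times\Delta_{h(r)}$, where $j$ is the number of nonzero $r_i$.
\item If $\rho>0$, then $Z_r=T(\Lambda,h(r))$ and $Z'_r=T(\Lambda',h(r))$, where $\rank\Lambda'=k$. For $\alpha>0$, we have $\rank\Lambda<k$ if and only if
\begin{equation}\label{eq:special}
y_1\leq1,\qquad y_2=\alpha,\qquad y_3=\beta,\qquad f_1(y)=\cdots=f_s(y)=0.
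\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
On the cube $C_r$, the functions $\rho,y_i,\theta,\psi$ are constant and take integer values. The functions $g_1,\dots,g_{N-2}$ take integer values there, and the last two round up to $-\frac12(1\pm\epsilon_1)\lfloor y_1/2\rfloor$. In particular, $\sum_j\lceil g_j\rceil=-\lfloor y_1/2\rfloor$. The fiber of $Z$ over $x\in C_r$ is therefore
\[ \big(\psi+\lceil g_1\rceil,\dots,\psi+\lceil g_N\rceil\big)+\Delta_{h(r)}, \]
and likewise for $Z'$. When one $r_i$ grows by one, $y_1$ changes by at most one. So $h$ drops by at least $NC-1\geq k+2$, as required.

If $\rho=0$, all the $g_j$ and $g_j'$ vanish, which gives (1).

Suppose that $\rho>0$, and write $x_i=\sigma_ir_i$, so that $\epsilon_i=\sigma_0\sigma_i$. On $C_r$, the vector $(\lceil g_j\rceil)_j$ is a constant plus $\Lambda\epsilon$. The rows of $\Lambda$ are those of $\pm B(y)$, those of $\pm\theta$ times the identity matrix, and the two rows $\mp\frac12\lfloor y_1/2\rfloor(1,0,\dots,0)$. Rescaling the $x_i$ and translating $u$ identifies $Z_r$ with $T(\Lambda,h(r))$. The matrix $\Lambda'$ has $\rho$ in place of $\theta$, so it has rank $k$. Finally,
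\[ \ker\Lambda=\{c\mid B(y)c=0,\quad\theta c=0,\quad\lfloor y_1/2\rfloor c_1=0\}. \]
This is zero unless $\theta=0$, that is, unless $y_2=\alpha$ and $y_3=\beta$. In that case $y\neq0$ if $\alpha>0$. By \eqref{eq:kernel}, the kernel is then nonzero exactly when all $f_l(y)$ vanish and $\lfloor y_1/2\rfloor y_1=0$. The last condition says that $y_1\leq1$.
\end{proof}

Let $\Pi$ be the set of positive integers $m$ for which $2D^2m^2+1$ is a square. Since $2D^2$ is not a square, the theory of Pell's equation shows that $\Pi$ is infinite and that each element is at least twice the previous one.

\begin{proposition}\label{prop:difference}
For all $a,m\in\N$ we have
\[ i_{P_a}(m;q)-i_{Q_a}(m;q)=(q-1)\,\delta_{a,m}(q), \]
where $\delta_{a,m}$ is a polynomial with nonnegative integer coefficients. It is zero unless $a\in\cA$ and $m\in\Pi$. If $a\in\cA$, it is nonzero for all sufficiently large $m\in\Pi$.
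\end{proposition}

\begin{proof}
The case $m=0$ is trivial. For $m\geq1$, apply Lemma \ref{lem:points} with $\alpha=Dm$ and $\beta=aDm$. By Proposition \ref{prop:shells}, the identity holds with
\[ \delta_{a,m}(q)=\sum_rq^{\nu(r)}\sum_{d\geq0}\big(\HF_{Z'_r}(d)-\HF_{Z_r}(d)\big)q^d. \]
Each inner sum is finite because $|Z_r|=|Z'_r|$. By Proposition \ref{prop:cubes}, it has nonnegative coefficients, and it is nonzero exactly when $h(r)\geq0$, $\rho>0$, and \eqref{eq:special} holds. By Lemma \ref{lem:equations}, this requires $a\in\cA$ and $m\in\Pi$.

Conversely, let $a\in\cA$ and let $m\in\Pi$ be large. Lemma \ref{lem:equations} gives a solution $\bar y\in\N^k$ of \eqref{eq:special} with all $\bar y_i\leq2(\alpha+\beta)$. Take $r_0=2(\alpha+\beta)$ and $r_i=r_0+\bar y_i$ for $i\geq1$. On this shell $\rho=r_0>0$ and $y=\bar y$, and $h(r)>0$ by \eqref{eq:K}. So $\delta_{a,m}\neq0$.
\end{proof}

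\begin{proposition}\label{prop:rational}
For every $a\in\N$, the series $E_{Q_a}(t,q)$ is a polynomial in $\Z[t,q]$ divided by a product of factors $1-t^bq^c$ with $b\geq1$ and $c\geq0$.
\end{proposition}

\begin{proof}
Write $h=h(m,r)$ for the function of Lemma \ref{lem:points} with $\alpha=Dm$ and $\beta=aDm$. A shell with $\rho=0$ contributes $(1+q)^j\sum_{|\gamma|\leq h}q^{|\gamma|}$, and the other shells are described by Proposition \ref{prop:cubes}(3). So Proposition \ref{prop:shells} gives
\[ E_{Q_a}(t,q)=\sum_{(m,r,\gamma)}w\,t^mq^{\nu(r)+|\gamma|}. \]
The sum is over $(m,r,\gamma)\in\N\times\N^{k+1}\times\N^N$ with $h\geq0$ and $|\gamma|\leq h+k$. The weight $w\in\Z[q]$ depends only on the supports of $r$ and $\gamma$ and on $\max(|\gamma|-h,0)\in\{0,\dots,k\}$.

Fixing these data splits the range of summation into finitely many Presburger sets. On each of them, $\nu(r)$ is $2|r|$ minus a constant. Decompose each set as in Theorem \ref{thm:presburger}. There are only finitely many triples for each $m$, so every period $v_i$ with $i\geq1$ has positive $m$-coordinate. Each piece is thus a product of geometric series, and contributes $w$ times a monomial divided by factors of the stated form.
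\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:encoding}]
Part (1) follows from Proposition \ref{prop:difference} at $q=1$ and from Proposition \ref{prop:rational}. Part (2) is contained in Proposition \ref{prop:difference}. If $a\in\cA$, the same proposition shows that the powers of $t$ occurring in $E_{P_a}-E_{Q_a}$ have exponents forming an infinite subset of $\Pi$. Part (3) follows from Lemma \ref{lem:gaps} with $\mathbb K=\C(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\cA$ computably enumerable but not computable, so that its complement is not computably enumerable. The polytopes $P_a$ and $Q_a$ can be computed from $a$. By Theorem \ref{thm:encoding}, each of the two conditions ``$E_{P_a}$ is rational'' and ``$E_{P_a}=E_{Q_a}$'' is equivalent to $a\notin\cA$. So both problems are undecidable.

It remains to write $P_a$ as a Minkowski sum for large $a$. Each set $I$ of $n$ independent rows of $A$ determines a point $v_I+av'_I$ at which those inequalities are tight, and $v_I,v'_I\in\Z^n$ by the choice of $D$. Whether this point lies in $P_a$ is decided by finitely many linear inequalities in $a$. So there is an $a_0\in\N$ such that the answer is independent of $a\geq a_0$, for every $I$. Call $I$ feasible if the answer is yes, and let $P'$ be the convex hull of the $v'_I$ for feasible $I$. Then $P'$ is the limit of $P_a/a$.

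By linear programming duality, any linear functional $\xi$ is a nonnegative combination of the rows in some feasible $I$. Hence $\max_{P_a}\xi=\xi(v_I)+a\,\xi(v'_I)$ for all $a\geq a_0$, and in the limit $\max_{P'}\xi=\xi(v'_I)$. Comparing support functions gives $P_{a_0+a}=P_{a_0}+aP'$ for all $a\in\N$. Take $P=P_{a_0}$.
\end{proof}

\section{The Riemann--Roch problem via toric geometry}\label{sec:toric}

Keep the notation of Section \ref{sec:construction}, with $\cA$ not computable. The Losev--Manin space $\LM_{p+3}$ is a smooth projective toric variety of dimension $p$. The rays of its fan are generated by the vectors $\pm\mathbf e_S$, where $\mathbf e_S\in\{0,1\}^p$ is the indicator vector of a nonempty subset $S\subseteq\{1,\dots,p\}$. There is a birational morphism
\begin{equation}\label{eq:CT}
\Mbar_{0,p+3}\longrightarrow\Bl_e\LM_{p+3}.
\end{equation}
For these facts see \cite[Theorem 1.1 and Section 3]{CT15}. The repetition of coordinates in the next proof is adapted from the same paper.

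\begin{lemma}\label{lem:divisors}
There are an integer $p$ and divisor classes $L_a,L'_a$ on $Y=\Bl_e\LM_{p+3}$, computable from $a$, such that for all $a,m\in\N$
\[ h^0(Y,mL_a)=i_{P_a}(m;1)+\partial_qi_{P_a}(m;1),\qquad h^0(Y,mL'_a)=i_{Q_a}(m;1)+\partial_qi_{Q_a}(m;1). \]
\end{lemma}

\begin{proof}
Let $R$ be $P_a$ or $Q_a$. Compute an integer $c\geq1$ such that $R$ lies in a lattice translate of $c$ times the standard simplex. Then $i_R(m;q)$ has degree at most $cm$. Put $\widehat R=R\times[0,c]$, so that
\[ i_{\widehat R}(m;q)=i_R(m;q)(1+q+\cdots+q^{cm}). \]
The dimension of $F_{cm}(m\widehat R\cap\Z^{n+1})$ is the sum of the coefficients of this polynomial in degrees at least $cm$. A term $q^j$ of $i_R(m;q)$ contributes $j+1$ to that sum. Hence
\begin{equation}\label{eq:weight}
\dim F_{cm}(m\widehat R\cap\Z^{n+1})=i_R(m;1)+\partial_qi_R(m;1).
\end{equation}

The polytopes $\widehat R$ are defined by inequalities whose integer normal vectors lie in a finite set independent of $a$. Let $\kappa$ bound the absolute values of their entries, and put $p=2\kappa(n+1)$. Let $\iota\colon\R^{n+1}\to\R^p$ list $\kappa$ copies of each of the functions $z_l$ and $-z_l$. The image of $\iota$ is cut out by equations of the form $\xi_i+\xi_j=0$, and its lattice points are $\iota(\Z^{n+1})$. Each of our normal vectors, viewed as a linear form on $\R^{n+1}$, is a sum of distinct coordinates of $\iota$. So $\iota(\widehat R)$ is the intersection of its supporting half-spaces with normals $\pm\mathbf e_S$.

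The constants in these half-spaces are integers computable from $a$. They define a torus-invariant divisor $H$ on $\LM_{p+3}$ such that the sections of $mH$ are the Laurent polynomials supported on $m\,\iota(\widehat R)$ \cite[Section 3.4]{F93}. Let $E\subseteq Y$ be the exceptional divisor. As in \cite[Section 4]{C26}, the sections of $m(H-cE)$ on $Y$ are those Laurent polynomials that also vanish to order at least $cm$ at $e$. By \eqref{eq:dual} and the affine invariance of $\HF$, they form a space of dimension \eqref{eq:weight}. Take $H-cE$ as the required class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RR}]
Take $X=\LM_{p+3}$ and $Y=\Bl_eX$. By Proposition \ref{prop:rational} and Lemma \ref{lem:divisors}, the series $\sum_mh^0(Y,mL'_a)t^m$ is rational for every $a$. By Proposition \ref{prop:difference},
\[ h^0(Y,mL_a)-h^0(Y,mL'_a)=\delta_{a,m}(1). \]
If $a\notin\cA$, this difference is always zero. If $a\in\cA$, it is nonzero exactly on an infinite subset of $\Pi$, because $\delta_{a,m}$ has nonnegative coefficients. In that case $\sum_mh^0(Y,mL_a)t^m$ is not rational, by Lemma \ref{lem:gaps}. An algorithm for either problem would therefore decide membership in $\cA$.

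For $\ell\geq p+3$, compose the forgetful map $\Mbar_{0,\ell}\to\Mbar_{0,p+3}$ with \eqref{eq:CT}. This gives a surjective morphism $f\colon\Mbar_{0,\ell}\to Y$ with $f_*\mathcal O=\mathcal O_Y$, so pulling back by $f$ preserves $h^0$ of every line bundle. The pullback is a fixed linear map of Picard lattices. Hence the classes $f^*L_a$ and $f^*L'_a$ are computable from $a$, and both problems are undecidable on $\Mbar_{0,\ell}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A85} D.~J. Anick, Diophantine equations, Hilbert series, and undecidable spaces, \textit{Ann. of Math.} 122 (1985), 87--112.

\bibitem{CLTU23} A.-M. Castravet, A. Laface, J. Tevelev, and L. Ugaglia, Blown-up toric surfaces with non-polyhedral effective cone, \textit{J. Reine Angew. Math.} 800 (2023), 1--44.

\bibitem{CT15} A.-M. Castravet and J. Tevelev, $\Mbar_{0,n}$ is not a Mori dream space, \textit{Duke Math. J.} 164 (2015), 1641--1667.

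\bibitem{C26} I. Cavey, Graded Ehrhart theory and toric geometry, \textit{Proc. Amer. Math. Soc.} 154 (2026), 1859--1866.

\bibitem{CP26} C. Crowley and E. Partida, Graded Ehrhart theory of unimodular zonotopes, arXiv:2603.07873.

\bibitem{CS93} S.~D. Cutkosky and V. Srinivas, On a problem of Zariski on dimensions of linear systems, \textit{Ann. of Math.} 137 (1993), 531--559.

\bibitem{F93} W. Fulton, \textit{Introduction to Toric Varieties}, Princeton University Press, 1993.

\bibitem{GS66} S. Ginsburg and E.~H. Spanier, Semigroups, Presburger formulas, and languages, \textit{Pacific J. Math.} 16 (1966), 285--296.

\bibitem{GK16} J.~L. Gonz\'alez and K. Karu, Some non-finitely generated Cox rings, \textit{Compos. Math.} 152 (2016), 984--996.

\bibitem{I69} R. Ito, Every semilinear set is a finite union of disjoint linear sets, \textit{J. Comput. System Sci.} 3 (1969), 221--231.

\bibitem{KMT26} M. Konoike, S. Miyashita, and K. Tani, Graded Ehrhart theory for type $A$ alcoved polytopes, arXiv:2611.35674.

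\bibitem{KLM13} A. K\"uronya, V. Lozovanu, and C. Maclean, Volume functions of linear series, \textit{Math. Ann.} 356 (2013), 635--652.

\bibitem{LM26} N. Libman and W. Miller, Graded Ehrhart theory for hypersimplices, arXiv:2608.27438.

\bibitem{M93} Yu.~V. Matiyasevich, \textit{Hilbert's Tenth Problem}, MIT Press, 1993.

\bibitem{Mi26} S. Miyashita, Canonical modules of harmonic algebras, arXiv:2612.15115.

\bibitem{RR24} V. Reiner and B. Rhoades, Harmonics and graded Ehrhart theory, arXiv:2407.06511.

\bibitem{S99} R.~P. Stanley, \textit{Enumerative Combinatorics, Volume 2}, Cambridge University Press, 1999.

\bibitem{Z62} O. Zariski, The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface, \textit{Ann. of Math.} 76 (1962), 560--615.

\end{thebibliography}

\end{document}
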